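\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathsf Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\spn}{\operatorname{sp}}
\newcommand{\wid}{\operatorname{wd}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\lc}{\lambda_{\mathrm c}}

\title{Failure of Hooke's law for the self-avoiding walk\\ on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

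\begin{document}
\maketitle

\begin{abstract}
We prove that the self-avoiding walk on $\mathbb Z^2$ does not respond linearly to a small pulling force: the ratio of extension to force is unbounded as the force tends to zero. Equivalently, the correlation length is not $O((z_{\mathrm c}-z)^{-1/2})$. In particular, if the correlation length exponent exists in the up-to-constants sense, it is strictly larger than the random walk value $1/2$. The proof uses no integrability. It rests on an exact reflection principle for planar self-avoiding walks and on a version of the pattern theorem that is uniform in the scale.
\end{abstract}

\section{Introduction}

Pull on the end of a long polymer with a small force $h$. An ideal chain behaves like a spring: its extension per monomer is proportional to $|h|$. Pincus~\cite{Pincus} predicted that excluded volume destroys this linear response, the extension being of order $|h|^{1/\bar\nu-1}$, where $\bar\nu$ is the size exponent. In the plane one expects $\bar\nu=3/4$~\cite{Nienhuis}. The force--extension relation is also the constitutive law that determines the shape of a polymer hanging in a field, as shown by Khettabi and Velenik~\cite{KV}. Its behavior at small force governs the slack parts of such a chain.

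For the self-avoiding walk, every nonzero force produces a nonzero extension, which depends analytically on the force~\cite{IV08,IV10,Beaton}. The extension vanishes with the force, by the sub-ballisticity theorem of Duminil-Copin and Hammond~\cite{DCH}; see~\cite{APPP} for a quantitative version. In dimensions $d\geq5$ the response is linear~\cite{HS}. On the honeycomb lattice, which has an integrable structure, the predicted exponents have recently been announced in~\cite{OAI}. On $\mathbb Z^2$, Lu~\cite{Lu} has used planarity to obtain new counting and displacement estimates. To our knowledge, however, no result excluded that the walk on $\mathbb Z^2$ has exactly the elasticity of an ideal chain. The difficulty is that $1/2$ is also the exponent of a planar curve of positive density, so that no volume argument can rule it out.

In the present paper, we exclude this possibility. We introduce the model in Section~\ref{sec:model} and state the results in Section~\ref{sec:results}. Section~\ref{sec:roadmap} describes the proof and its sources.

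\paragraph{Notation conventions.}
Paths are considered up to translation, and $\eta_i$ is the height (second coordinate) of the $i$-th vertex. We write $\wid$ for the horizontal range of a path and $\diam$ for its $\ell^\infty$-diameter. The constants $c,C\in(0,\infty)$ may change from line to line, and $\asymp$ denotes equality up to such constants.

\subsection{The model and its thermodynamic quantities}\label{sec:model}

For a self-avoiding walk $\gamma$ on $\mathbb Z^2$, let $|\gamma|$ be its length and $X(\gamma)$ its displacement. As in~\cite{KV}, the \emph{free energy} is
\[
f(h)=\lim_{n\to\infty}\frac1n\log\sum_{|\gamma|=n}e^{\langle h,X(\gamma)\rangle},\qquad h\in\mathbb R^2 .
\]
It is convex, and $\nabla f(h)$ is the extension per monomer. We write $\lc=f(0)=\log\mu$, where $\mu$ is the connective constant. For $\lambda>\lc$, that is, at fugacity $z=e^{-\lambda}<z_{\mathrm c}=1/\mu$, the \emph{inverse correlation length} is
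\[
\nu_\lambda(x)=-\lim_{k\to\infty}\frac1k\log\sum_{X(\gamma)=[kx]}e^{-\lambda|\gamma|}.
\]
The \emph{rate function} $J$ is the Legendre transform of $f$.

\subsection{Main results}\label{sec:results}

\begin{theorem}\label{thm:main}
For the self-avoiding walk on $\mathbb Z^2$,
\[
\limsup_{h\to0}\frac{f(h)-f(0)}{|h|^2}=+\infty ,
\]
and the same holds when $h\to0$ along any fixed direction.
\end{theorem}

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item Hooke's law fails: $\limsup_{h\to0}|\nabla f(h)|/|h|=\infty$.
\item For every $x$, $\liminf_{\lambda\downarrow\lc}\nu_\lambda(x)/\sqrt{\lambda-\lc}=0$. In particular, if $\nu_\lambda(e_1)\asymp(\lambda-\lc)^{\bar\nu}$ near $\lc$, then $\bar\nu>1/2$.
\item $\liminf_{v\to0}(J(v)-J(0))/|v|^2=0$.
\item For every $c>0$, the expectation of $\exp(c|X|^2/n)$ under the uniform measure on $n$-step walks is unbounded in $n$.
\end{enumerate}
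\end{corollary}

\begin{remark}
These statements are unconditional, but they are qualitative and hold along a sequence of scales. We do not obtain a power-law improvement, and we do not prove that the mean-square displacement is superlinear.
\end{remark}

\subsection{Roadmap to the paper}\label{sec:roadmap}

Since $f(h)-f(0)\leq|h|$, the failure of the first assertion of Theorem~\ref{thm:main} would give a constant $C_0$ such that
\begin{equation}\label{eq:H}\tag{H}
f(h)-f(0)\leq C_0|h|^2\qquad\text{for all }h\in\mathbb R^2 .
\end{equation}
Under~\eqref{eq:H}, the $L$-neighborhood of a typical long walk of length $n$ has area at most $Cn$, with $C$ independent of $L$. We show that the walk nevertheless leaves holes of total area $cn$ at each of infinitely many scales, which is absurd.

For this, we must unfold the walk in the manner of Hammersley and Welsh~\cite{HW} at a \emph{bounded} cost per fold, whatever the scale. Section~\ref{sec:unfold} does so, without using~\eqref{eq:H}. The closest earlier work is~\cite{Lu}, where the left--right order of the two branches at a fold is used to reduce the cost of unfolding. Our injection is built by compressions, as in extremal set theory~\cite{Frankl}. Section~\ref{sec:H} collects consequences of~\eqref{eq:H}. Section~\ref{sec:renewal} shows that critical bridges have many renewal points at infinitely many scales. Section~\ref{sec:proofs} produces the holes. It adapts Hammersley's renewal proof of Kesten's pattern theorem (see~\cite{Grimmett}) and uses the coding lemma of Paturi, Pudl\'ak and Zane~\cite{PPZ}.

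\section{Unfolding at bounded cost}\label{sec:unfold}

\subsection{Bridges}

The \emph{mass} of a set $\mathcal S$ of paths, possibly with marked times, is $\Z(\mathcal S)=\sum_{\gamma\in\mathcal S}\mu^{-|\gamma|}$. The mass of all $n$-step self-avoiding walks lies between $1$ and $e^{o(n)}$.

A \emph{bridge} is a self-avoiding walk with $\eta_0<\eta_i\leq\eta_n$ for $0<i\leq n$. Its \emph{span} is $\spn=\eta_n-\eta_0$. A \emph{renewal time} splits it into two bridges. Cutting at all renewal times gives its irreducible factors, which we call \emph{pieces}. By Kesten's relation (\cite{Kesten}, \cite[Section~4.2]{MS}), the irreducible bridges have total mass one. They thus carry a probability measure $\PP$, and the mass of a bridge is the probability that an i.i.d.\ concatenation begins with it. The law $\PP$ is invariant under the \emph{flip}, that is, reflection in a vertical line. It is also invariant under reversing the order of all steps but the first, which exchanges the two ends.

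Let $\beta(t)$ be the mass of the bridges of span at most $t$, including the empty one, and let $q(t)=\PP(\spn>t)$. Then $\beta$ is a renewal function, so $\beta(t)\to\infty$ and
\begin{equation}\label{eq:ren}
\beta(t')\leq\lceil t'/t\rceil\beta(t),\qquad q(t)\beta(t)\leq1,\qquad \EE\min(\spn,t)\asymp t/\beta(t);
\end{equation}
see~\cite{Erickson} for the last estimate. We set
\[
\beta_k=\beta(2^k),\qquad q_k=q(2^k),\qquad\tilde\beta_k=\sum_{j=0}^k\beta_j,\qquad s_k=\tilde\beta_k/\beta_k .
\]

\subsection{A reflection principle}

Let $R_p$ reflect vertically all the steps of a path after time $p$. These involutions commute. Let $V$ be a nearest-neighbor path and $\tau$ its last time at maximal height. We call $V$ a \emph{fold} if its parts before and after $\tau$ are each self-avoiding. The \emph{depth} of a point is its vertical distance to $V_\tau$.

A fold is \emph{regular to depth $D$} if some simple planar curve $\hat V$, both of whose ends are downward vertical rays, runs at depths less than $D$ through the same arcs as $V$, in the same order. This is no condition when $D=0$. When $D>0$, the step arriving at $V_\tau$ is horizontal. We call $V$ \emph{positive} if this step goes to the right. The initial ray of $\hat V$ is then to the left of its final ray.

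\begin{lemma}\label{lem:reflection}
Let $u\geq1$, $a$ and $n$ be integers. Let $\mathcal V$ be the set of positive folds of length $n$ that are regular to depth $4u$ and satisfy $\eta_\tau-\eta_0\in[a,a+u]$. There is an injection $V\mapsto R_{p(V)}V$ from $\mathcal V$ into the self-avoiding walks such that $p=p(V)$ satisfies
\begin{equation}\label{eq:P}
p\leq\tau,\qquad \eta_p=\max_{i\leq p}\eta_i\geq\eta_0+a,\qquad\min_{p\leq i\leq\tau}\eta_i\geq\eta_p-u .
\end{equation}
\end{lemma}

\begin{proof}
Consider a bipartite graph between $\mathcal V$ and the self-avoiding walks. Join $V$ to $\gamma=R_pV$ by a \emph{P-edge} labeled $p$ if~\eqref{eq:P} holds. Join $V$ to $\gamma=R_rV$ by an \emph{F-edge} labeled $r$ if $V$ stays strictly below $V_r$ after time $r$. The edge labeled $\tau$ always exists and is of both types.

\smallskip\emph{Squares.} Suppose that $\gamma$ has a P-edge labeled $p$ to $V$ and an F-edge labeled $r>p$ to $V'$. We claim that $\gamma'=R_pR_r\gamma$ is self-avoiding, with an F-edge labeled $r$ to $V$ and a P-edge labeled $p$ to $V'$.

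Split $\gamma=ABC$ at times $p$ and $r$, with $B$ going from height $0$ to height $\Delta$. Then $\gamma'=A\bar BC'$, where $\bar B$ is the mirror image of $B$ and $C'$ is a translate of $C$. Neither $V$ nor $V'$ rises above height $u$, so $B$ stays within the heights $[-u,u]$. The conditions on the two edges follow, and it remains to check self-avoidance.

Write $\hat V=\hat A\bar B\hat C$, and write the mirror image of $\hat V'$ in height $0$ as $\check A\bar B\check C$. Apart from the endpoints of $\bar B$,
\[
\hat A\subset\{\eta\leq0\},\quad\check A\subset\{\eta\geq0\},\quad\hat C\subset\{\eta<-\Delta\},\quad\check C\subset\{\eta>-\Delta\}.
\]
Both curves are simple, so $\bar B$ avoids $A$ and $C'$. A point $x\in A\cap C'$ would have height in $(-u,0]$ and would therefore belong to $\hat A\cap\check C$. Consider the curve that comes from the left at a very low height, follows $\hat A$ to $x$, follows $\check C$ to a very large height and leaves to the right. By positivity, it separates the two rays of $\check A\bar B\hat C$. Yet it can meet the latter curve only where $\hat A$ touches $\check A$ at height $0$. These contacts differ from $x$ and disappear when $\hat A$ is pushed slightly down. This contradiction proves the claim.

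\smallskip\emph{Compression.} Put a particle on each $V\in\mathcal V$. For $p=0,1,\dots,n$ in turn, move the particle from $V$ to $\gamma$ along every P-edge labeled $p$ for which $V$ is occupied and $\gamma$ is empty. We claim that, before step $p$, no F-edge with label at least $p$ has both ends occupied.

Suppose this holds before step $p$, but that afterwards both ends $V',\gamma$ of an F-edge labeled $r>p$ are occupied. Then $V'$ was already occupied, so $\gamma$ has just received a particle from some $V$. In the resulting square, $V$ was occupied, so $\gamma'$ was empty. The particle at $V'$ has therefore moved to $\gamma'$, a contradiction.

Applied to the edge labeled $\tau(V)$, this shows that the particle at $V$ has moved by step $\tau(V)$. The final positions define the injection.
\end{proof}

A renewal time $\tau$ of a bridge $\gamma$ is called regular, or positive, if the fold $R_\tau\gamma$ is. Partition the heights into intervals of $u+1$ integers and apply Lemma~\ref{lem:reflection}, or its mirror image, to each interval. This associates a bridge $R_pR_\tau\gamma$ to every pair $(\gamma,\tau)$ that is regular to depth $4u$. We call this operation \emph{crimping}. For $u=0$, it just forgets $\tau$. By~\eqref{eq:P}, it has the following properties.
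\begin{itemize}
\item It preserves the length and all horizontal coordinates, and it changes heights by at most $2u$.
\item It only changes steps in a time interval ending at $\tau$, during which $\gamma$ stays within vertical distance $2u$ of $\gamma_\tau$.
\item It neither creates nor destroys renewal times at vertical distance more than $4u$ from $\gamma_\tau$.
\item If the image determines the height of $\gamma_\tau$ up to an error $\sigma$, then it has at most $C(1+\sigma/(u+1))$ preimages.
\end{itemize}

\subsection{Cutting at a regular renewal time}

The next lemma replaces a regular renewal time by an unconstrained one. Let $t=2^l$. To \emph{cut} at $\tau$ means to crimp with some $u\leq t/100$, and then to replace a run of pieces lying within vertical distance $t$ of $\gamma_\tau$ by two bridges of span at most $t$. The run may be reduced to a single renewal point. The time between the two new bridges is marked.

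\begin{lemma}\label{lem:cut}
Let $\mathcal S$ be a set of pairs $(\gamma,\tau)$, where $\tau$ is regular to depth $D$ and at vertical distance more than $t$ from both ends. Let $\mathcal S^*$ be the set of all marked bridges that can be obtained from them by cutting. Then
\[
\Z(\mathcal S)\leq C\Bigl(1+\frac t{D+1}\Bigr)\frac{s_l}{\beta_l}\,\Z(\mathcal S^*).
\]
\end{lemma}

\begin{proof}
Choose multiples $g_-,g_+$ of $t/8$ such that the distances from $\gamma_\tau$ to the bottom and to the top exceed them by amounts in $[t/4,3t/8)$. The \emph{cluster} is the set of renewal points at distance more than $g_-$ from the bottom and more than $g_+$ from the top. Let $\sigma\in\{1,2,4,\dots,t\}$ be minimal such that its vertical extent is at most $\sigma$. Crimp with $u=\lfloor\min(\sigma/100,D/4)\rfloor$.

If $u\geq1$, some point of the cluster is at distance more than $\sigma/4$ from $\gamma_\tau$, and it survives. In all cases, the cluster of the image is nonempty, has extent at most $2\sigma$ and locates $\gamma_\tau$ up to $C\sigma$. For fixed $g_\pm$ and $\sigma$, the multiplicity is thus at most $C(1+t/(D+1))$.

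Now remove the bridge between the first and last points of this cluster, which costs a factor $\beta(2\sigma)$. Insert two arbitrary bridges of span at most $t$, which gains $\beta(t)^2$. The resulting marked bridge determines $g_\pm$ up to $C$ choices, and $g_\pm$ determine the inserted part. Summing over $\sigma$ gives the factor $C\tilde\beta_l/\beta_l^2$.
\end{proof}

\subsection{Slopes and chains}

We use the extrema of Neveu and Pitman~\cite{NP}. Let $T\geq1$ be an integer. A time $\tau$ is a \emph{$T$-maximum} of a walk if two conditions hold. Run forward from $\tau$, the walk descends by $T$ or ends before returning to height $\eta_\tau$. Run backward from $\tau$, it descends by $T$ or ends before exceeding $\eta_\tau$. We define $T$-minima symmetrically.

If the vertical range is at least $T$, maxima and minima alternate. The subwalks between consecutive ones are the \emph{$T$-slopes}. They are bridges or reflected bridges, have span at least $T$, and never backtrack by $T$. The two remaining end parts have vertical range less than $T$. Let $U_T$ be the sum of the spans of the slopes, with $U_T=0$ if the range is less than $T$. The set of extrema, and hence $U_T$, decreases with $T$.

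To \emph{unfold} a walk means to discard the end parts, reflect the descending slopes, and mark the \emph{junctions} between slopes. For $n$-step walks, this decreases masses by a factor at most $e^{o(n)}$.

Let $T=2^k$, $t=2^l\leq T/128$ and $M\geq1$. A \emph{chain} is a bridge of span at most $MT$, split by marked junctions into bridges of span at least $T$, whose junctions are regular to depths $D_i\leq t$ with
\begin{equation}\label{eq:margins}
\prod_i\Bigl(1+\frac t{D_i+1}\Bigr)\leq C_1^M .
\end{equation}

\begin{lemma}\label{lem:chain}
There is an absolute constant $C_1$ with the following property. If $U_{2T}>0$ and $U_T\leq MT$, then unfolding the $T'$-slopes gives a chain for some $T'\in[T,2T)$.
\end{lemma}

\begin{proof}
Let $r$ be the smaller of the spans of two consecutive $T'$-slopes. Follow both from their junction until they first reach depth $r$, and attach downward rays. Neither slope returns afterwards to depth $r-T'$, so the junction is regular to that depth. The $T'$-slopes with $T'\geq T$ form a nested family of unions of $T$-slopes, with at most $2M$ members. Since $\sum_{m=1}^T\log(1+t/m)\leq CT$, averaging the logarithm of the product in~\eqref{eq:margins} over $T'$ concludes the proof.
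\end{proof}

We shall treat each junction in one of three ways: \emph{keep} it, \emph{cut} at it, or \emph{erase} it by crimping with $u=\lfloor D_i/4\rfloor$. Erasing is used only when $t=T/128$. The cuts split the result into bridges, which we call \emph{blocks}.

\begin{proposition}\label{pro:chain}
Let $\mathcal C$ be a set of chains, each with a prescribed treatment involving $m$ cuts, and let $\mathcal C^*$ be the set of possible results. Then
\[
\Z(\mathcal C)\leq C^M(s_l/\beta_l)^m\,\Z(\mathcal C^*).
\]
\end{proposition}

\begin{proof}
We may assume that each $D_i+1$ is a power of two. At a cost $C^M$, we fix the treatment, the $D_i$, and the heights of the junctions up to an error $T$. An operation at one junction does not affect the regularity of the others. We erase junctions from the top down, each at a cost $C(1+T/(D_i+1))$. We then apply Lemma~\ref{lem:cut} at each cut, with the times of the earlier marks fixed from the start and those of the later marks fixed from the end. The bound follows from~\eqref{eq:margins}.
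\end{proof}

The span of a block differs by at most ten percent from the total span of the slopes it comes from. A piece of a block with span larger than $t$ has not been inserted. Its horizontal trajectory is therefore that of a subwalk of these slopes and their two neighbors.

\section{Consequences of Hooke's law}\label{sec:H}

We assume~\eqref{eq:H} from now on, and constants may depend on $C_0$.

\subsection{Irreducible bridges}

Let an irreducible bridge have $\wid\in[w,2w]$ and $|X_1|\leq w/2$. Up to a flip, its rightmost point is at horizontal distance at least $w/4$ from both ends. Attach leftward rays along its bottom and just above its top. After a quarter turn, it is a fold that is regular to depth $w/4$. Lemma~\ref{lem:reflection} with $u=\lfloor w/100\rfloor$, or plain unfolding if $u=0$, gives a map of bounded multiplicity to irreducible bridges with the same length and span, and with $|X_1|\geq w/4$ and $\wid\leq4w$. We call this map \emph{opening}.

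\begin{lemma}\label{lem:pieces}
For $t,A\geq1$,
\begin{gather*}
q(t)\asymp\PP(\diam>t)\asymp1/\beta(t),\\
\PP\bigl(t<\spn\leq2t,\ \wid\notin[t/A,At]\bigr)\leq Ce^{-c\sqrt A}/\beta(t).
\end{gather*}
\end{lemma}

\begin{proof}
The generating function of bridges is a geometric series in that of irreducible bridges. Hence~\eqref{eq:H} gives $\EE\exp(\langle h,X\rangle-C_0|h|^2|\gamma|)\leq1$. Let $\varphi(r)=\EE\min(1,|\gamma|/r^2)$. Taking $h=\pm e_1/r$ and $h=e_2/r$, we get
\begin{equation}\label{eq:tilt}
\EE\bigl[\cosh(X_1/r)-1+e^{\spn/r}-1;\ |\gamma|\leq r^2\bigr]\leq C\varphi(r).
\end{equation}
Together with opening, this yields
\begin{equation}\label{eq:short}
\PP(|\gamma|\leq r^2,\ \diam\geq Ar)\leq Ce^{-cA}\varphi(r).
\end{equation}

Let $r$ range over $t2^{\mathbb Z}$ and put $A_r=A_0\max(r/t,t/r)^{1/2}$. Since $|\gamma|\leq\spn\cdot(\wid+1)$, a piece with $r^2/4<|\gamma|\leq r^2$ and $\spn\leq r/A_r$ has width at least $cA_rr$. We also have $\min(1,r^2/t^2)\varphi(r)\leq\varphi(t)$. By~\eqref{eq:short}, such pieces contribute at most $\varphi(t)/2$ to $\varphi(t)$ when the constant $A_0$ is large. Thus
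\[
\varphi(t)\leq2q(t/A_0)+2\sum_{r\leq t}(r/t)^2q(r/A_r).
\]
By~\eqref{eq:ren}, the term of index $r$ is at most $C(r/t)^{1/2}/\beta(t)$. So $\varphi(t)\leq C/\beta(t)$. Conversely, \eqref{eq:ren} and~\eqref{eq:tilt} give $c/\beta(t)\leq\EE\min(1,\spn/t)\leq C\varphi(t)$. The terms with $r/t$ small can therefore be discarded, and $q(ct)\geq c/\beta(t)$. With~\eqref{eq:ren} and~\eqref{eq:short}, this proves the first line.

For the second line, a piece with $t<\spn\leq2t$ and $\wid<t/A$ has length at most $Ct^2/A$. One with $\wid\in[A't,2A't]$, where $A'\geq A$, has length at most $CA't^2$. Apply~\eqref{eq:short} in both cases.
\end{proof}

\subsection{Long walks}

A property holds for \emph{typical} walks if the $n$-step walks violating it have mass tending to $0$ as $n\to\infty$, all scales being fixed. Typical walks thus have mass at least $1/2$ for large $n$.

\begin{lemma}\label{lem:count}
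For every $L\geq1$, a typical walk has at most $Cn/L^2$ edge-disjoint subwalks of diameter at least $L$. Moreover, $U_T\leq Cn/T$ typically.
\end{lemma}

\begin{proof}
Let $T=2^k\geq128$. Consider the walks with $\lceil U_T/T\rceil=M$ and $U_{2T}>U_T/4+C_2n/T$. Unfold them and erase all junctions. This gives bridges of length at most $n$ and span at least $U_{2T}/2$. By Proposition~\ref{pro:chain} and~\eqref{eq:H} with $h=be_2/T$, these walks have mass at most
\[
e^{o(n)}C^M\exp\bigl(C_0b^2n/T^2-b(M-1)/8-bC_2n/(2T^2)\bigr).
\]
Choose $b$ and then $C_2$ large. We get $U_{2T}\leq U_T/4+C_2n/T$ typically, and $U_T\leq Cn/T$ by induction.

During a subwalk of vertical range at least $3T$ that avoids the end parts, the running maximum of the unfolded walk increases by at least $T$. There are thus at most $U_T/T+2$ edge-disjoint subwalks of that range. The same holds horizontally.
\end{proof}

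\begin{lemma}\label{lem:onesided}
Let $W\leq W'$ be positive integers. The following holds for a typical walk and any family of edge-disjoint subwalks of diameter at least $W'$. There are at most $Cn\sqrt{W/W'}$ times at which some coordinate is within $W$ of its minimum or maximum over the remainder of the current subwalk.
\end{lemma}

\begin{proof}
By subdividing, we may assume that the diameters are at most $2W'$. The future minimum of a coordinate is monotone in time. So the subwalks split into at most $Cn/(WW')$ time intervals on which it varies by at most $W$. The vertices to be counted in one interval lie in a strip of width $2W$, and there are at most $CW(\diam+1)$ of them. With $L=\sqrt{WW'}$, Lemma~\ref{lem:count} bounds the sum of the quantities $\diam+1$ by $CLn/(WW')+Cn/L$.
\end{proof}

Fix $T'\in[T,2T)$. All the times in a $T'$-slope or in an end part are of the type counted in Lemma~\ref{lem:onesided}, with $W=2T$. So those of diameter at least $C'T$ carry at most $n/8$ steps if $C'$ is large. The others have at most $C(C'T)^2$ steps each. Call a slope \emph{tame} if it has two neighbors on each side and all five have diameter at most $C_3T$. At most $Cn/(C_3T)^2$ slopes have a larger diameter. For large $C_3$ we conclude that, typically,
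\begin{equation}\label{eq:tame}
\text{tame slopes carry at least $n/2$ steps, and there are at least $cn/T^2$ of them.}
\end{equation}

\subsection{Three classes of bridges}

Let $\theta_k=\beta_k^{-1}\sum_b\mu^{-|b|}e^{-\spn(b)/2^k}$, where the sum is over bridges of span at least $2^{k-1}$. By~\eqref{eq:ren}, $\theta_k\leq C\sum_{j\geq k-2}2^{k-j}\log(\beta_{j+1}/\beta_j)$. Hence
\begin{equation}\label{eq:theta}
\sum_{k=k_1}^{k_2}\theta_k\leq C+C\log(\beta_{k_2}/\beta_{k_1}).
\end{equation}
With $T=2^k$ and constants fixed in the proof below, we define three classes \emph{of index $k$}.
\begin{itemize}
\item A \emph{foldable} bridge has a marked renewal time that is regular to depth $cT$, and both of its parts have span in $[T/2,CT]$.
\item A \emph{broad} piece has span in $[T/2,C_4T]$. Before reaching its last row, it goes at least $T$ to the left and at least $T$ to the right of its starting point.
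\item A \emph{narrow} piece has span in $[4C_4T,CT]$ and width at most $T/4$.
\end{itemize}
Call $k$ \emph{$A$-smooth} if $\theta_j\leq A/s_k$ whenever $|j-k|\leq C_5$.

\begin{proposition}\label{pro:classes}
We have $s_k\theta_k\geq c$ for $k\geq7$. If $k$ is $A$-smooth and $s_k$ is large in terms of $A$, then the foldable bridges of index $k$ have mass at least $c_A\beta_k/s_k$. The broad pieces and the narrow pieces of index $k$ then each have mass at least $c_A/(s_k\beta_k)$.
\end{proposition}

\begin{proof}
Unfold typical walks into chains, with $t=T/128$ and $M=Cn/T^2$. If we cut at every junction, Proposition~\ref{pro:chain} and~\eqref{eq:tame} give
\[
\tfrac12\leq e^{o(n)}C^M\sum_{cM\leq N\leq M}(s_k\theta_k)^N ,
\]
which proves the first claim. More generally, suppose that each of these chains contains $cM$ disjoint runs of slopes that yield blocks in a class $\mathcal B$. Cut at all junctions that are not interior to these runs. If $s_k\theta_k\leq CA$, the same inequality gives
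\begin{equation}\label{eq:budget}
\Z(\mathcal B)\geq c_A\beta_k/s_k .
\end{equation}
By~\eqref{eq:margins}, at most $CM/\log(1/\varepsilon)$ junctions have $D_i+1\leq\varepsilon t$. So~\eqref{eq:budget} applies to foldable bridges: take a tame slope and its successor, and keep their junction.

For the other two classes, divide the walk into consecutive \emph{cells} of diameter between $W'$ and $2W'$, where $W'=KT$. Call a time \emph{good} if it belongs to a tame slope and, later in the same cell, the walk goes $10C_3T$ to its left and $10C_3T$ to its right. For large $K$, Lemma~\ref{lem:onesided} leaves at least $n/4$ good times. There are at most $Cn/W'^2$ cells, each with at most $CW'^2$ steps. So at least $cn/W'^2$ cells contain $cW'^2$ good times, and hence at least $cK^2$ entire slopes, with $c$ independent of $K$. Since $U_T\leq Cn/T$, for half of these cells the slopes that meet the cell and their two neighbors have total span at most $C_KT$. In each such cell we select one of two runs, and erase its interior junctions.

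The first run starts one slope before that of a good time, and ends one slope after the last slope meeting the cell. We use it with a fixed large $K$, which determines $C_4$. The second run consists of the slopes contained in the cell, except for the first and the last. We use it with a much larger $K$, a power of two, and with $T/(8K)$ in place of $T$. The cell then has diameter at most $T/4$, and the run has span at least $cKT\geq8C_4T$. We choose $C_5$ to cover this change of scale. A positive fraction of the selected runs are disjoint, so~\eqref{eq:budget} applies in both cases.

Finally, consider the bridges of span at most $CT$ that have a renewal point at distance at least $\delta T$ from both ends, for a fixed small $\delta$. Split them at the first such point. The second parts have mass at most $C_A\beta_k/s_k$ by smoothness, if $C_5$ is large enough. The first parts have mass at most $C_A/s_k$, since any bridge of span at most $T$ can be appended to them injectively. The product is negligible compared with~\eqref{eq:budget}. Every other block consists of one piece surrounded by two bridges of span at most $\delta T$. That piece is broad in the first case and narrow in the second. Dividing by $\beta_k^2$ concludes the proof.
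\end{proof}

\section{Abundance of renewal points}\label{sec:renewal}

\begin{proposition}\label{pro:renewal}
Under~\eqref{eq:H}, $\liminf_{k\to\infty}s_k<\infty$.
\end{proposition}

Here is the idea. If $s_k$ is large, two independent bridges folded at a common endpoint avoid each other with probability about $s_k/\beta_k$. Whenever one of them produces a piece much longer than all the previous ones, at most one of the two orientations of this piece is allowed. This already accounts for the whole factor $1/\beta_k$. Hence almost every piece must be allowed in some orientation. We shall see that broad and narrow pieces cannot both be allowed.

\subsection{Choice of scales}

Suppose that $s_k\to\infty$. Let $k^*\to\infty$ along scales at which $s:=s_{k^*}=\max_{k\leq k^*}s_k$. Put
\[
\beta=\beta_{k^*},\qquad k'=k^*-\lfloor s/4\rfloor,\qquad R=\lceil s^{1/4}\rceil .
\]
For $m\geq1$, let $k(m)$ be the last scale with $\tilde\beta_k\leq2^{-m}\tilde\beta_{k^*}$. Since $\beta_k\geq\tilde\beta_k/s$ for $k\leq k^*$,
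\begin{equation}\label{eq:scales}
\beta_{k'}\geq3\beta/4,\qquad\beta_{k(m)}\geq2^{-m}\beta/3 .
\end{equation}
Fix an integer $m^*$ and let $k_0=k(m^*)$. In this section, $O(\cdot)$ and $o(\cdot)$ refer to $k^*\to\infty$ and may depend on $m^*$, whereas $c$ and $C$ do not. Since $(k'-k_0)\beta_{k_0}\leq s\beta$, we have $k'-k_0=O(s)$.

\subsection{The two-sided bridge}

Let $\PP$ also denote the law of a two-sided concatenation of i.i.d.\ pieces. We read its two \emph{arms} outward from the origin, and \emph{depth} means vertical distance to the origin. The \emph{$k$-prefix} of an arm consists of the pieces preceding its first piece of span larger than $2^k$.

Let $\cA(D)$ be the event that the origin is reached by a step to the right and is regular to depth $D$. Let $\cA_k=\cA(\min(2^k,\sigma_k))$, where $\sigma_k$ is the larger span of the two $k$-prefixes. These events decrease with $k$. Let $\cH_k=\{\sigma_k\leq2^k\}$. Finally, let $\omega_k$ be the piece following the shorter $k$-prefix, with ties resolved in favor of the past arm. The event $\cA_k\cap\cH_k$ depends only on the two prefixes and on $\omega_k$.

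\begin{lemma}\label{lem:two}
For $j\geq k$, the following bounds hold.
\begin{enumerate}
\item[(a)] $\PP(\cA(2^k),\text{ and some renewal point has depth in }(2^k,3\cdot2^k])\leq C/\beta_k$. In particular, $\PP(\cA_k\setminus\cH_k)\leq C/\beta_k$.
\item[(b)] $\PP(\cA_k\cap\cH_k,\ \spn(\omega_k)>2^j)\leq Cs_k/\beta_j$.
\item[(c)] $\PP(\cA_{k'})\geq cs/\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Stop each arm at its first renewal point deeper than $2^k$. To each stopped arm of span at most $3\cdot2^k$, append an arbitrary bridge of span at most $2^k$. Crimp at the origin with $u=\lfloor2^k/100\rfloor$; this has bounded multiplicity. If both arms were extended, we have gained $\beta_k^2$ and the images have mass at most $C\beta_k$. Otherwise we have gained $\beta_k$. The image then consists of a piece of span larger than $2^k$ and a bridge of span at most $C2^k$, so the images have mass at most $C$.

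(b) Suppose that $\sigma_k\in(\sigma/2,\sigma]$, where $\sigma$ is a power of two. Crimp the bridge formed by the two prefixes and $\omega_k$, with $u=\lfloor\sigma/100\rfloor$. The multiplicity is bounded. The image consists of a piece of span larger than $2^{j-1}$ and a bridge of span at most $3\sigma$. The piece following the longer prefix contributes a factor $q_k$. Summing $Cq_kq_{j-1}\beta(3\sigma)$ over $\sigma$, and adding $q_kq_j$ for the case $\sigma_k=0$, gives the bound.

(c) By~\eqref{eq:theta} and~\eqref{eq:scales}, at least $s/8$ indices $k\in[k'+C,k^*]$ are $C$-smooth, and $s_k\asymp s$ for them. Their foldable bridges have total mass at least $c\beta$, counted with multiplicity. Let $N_k^\pm$ be the numbers of renewal points of the two arms at depths in $[2^{k-1},C2^k]$. Summing over these indices,
\[
c\beta\leq\EE\Bigl[\mathbf 1_{\cA_{k'}}\sum_kN_k^-N_k^+\Bigr].
\]
We can decide $\cA_{k'}$ while revealing one of the arms only up to a renewal point of depth at most $2^{k'+1}$. About the rest of that arm, we know at most that its first piece has span larger than $2^{k'}$. Its conditional mean of $N_k$ is at most $C\beta\theta_{k-1}\leq C\beta/s$. Indeed, the conditioning costs $1/q_{k'}\asymp\beta_{k'}$, and this is recovered by prefixing an arbitrary bridge of span at most $2^{k'}$. For the other arm, the conditional mean of $\sum_kN_k$ is at most $C\beta$. Hence $c\beta\leq C\PP(\cA_{k'})\beta^2/s$.
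\end{proof}

\subsection{Records}

A piece has \emph{scale} $j$ if its span is in $(2^j,2^{j+1}]$. It is a \emph{record} if $j\geq k_0$ and $j$ exceeds the scales of all earlier pieces of its arm. In each arm, records occur at the different scales independently, with probabilities $p_j=1-q_{j+1}/q_j$. Given their scales, the records and the runs of pieces between them are independent. By Lemma~\ref{lem:pieces}, $\sum_{k_0\leq j<k'}p_j=O(1)$.

Call $j\in[k_0,k')$ \emph{crowded} if $p_j>s^{-1/2}$ or $j\geq k'-R$. There are $O(\sqrt s)$ crowded scales. Call a record \emph{movable} if its scale is less than $k'$ and it is not the first record of its arm. Let $\cG$ be the event that $\cH_{k_0}$ holds and that the records of scale less than $k'$ in the two arms have the following properties.
\begin{itemize}
\item There are at most $\log s$ of them. Their scales are not crowded and differ pairwise by at least $R$.
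\item The run following a record of scale $j$ has span at most $s2^j$.
\item A movable record of scale $j$ has width in $[2^j/s,s2^j]$.
\end{itemize}
On $\cA_{k'}$, a record at a given scale $j<k'$ implies the event of Lemma~\ref{lem:two}(a) with $k=j$. Records at crowded scales thus contribute $O(\sqrt s/\beta)$. Conditionally on the $k_0$-prefixes and on $\omega_{k_0}$, the other requirements on the records fail with probability $o(1)$. Indeed, the expected number of close pairs at non-crowded scales is $O(R/\sqrt s)$, a run has mean span at most $C2^j$, and Lemma~\ref{lem:pieces} controls the widths. Since $\PP(\cA_{k_0})=O(s/\beta)$, we obtain
\begin{equation}\label{eq:lower}
\PP(\cA_{k'}\cap\cH_{k'}\cap\cG)\geq cs/\beta .
\end{equation}

\subsection{Attachments}

Fix scales $k_-<k_+$, and decide which of the two arms is to be called $Y$ and which $Z$. An \emph{attachment of scale $j\geq k_-$} is a finite two-sided bridge whose arms $Y$ and $Z$ end with pieces $\omega$ and $\zeta$, such that:
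\begin{itemize}
\item $\zeta$ has scale $j$, and $2^{j+R}<\spn(\omega)\leq2^{k_+}$;
\item the parts preceding $\omega$ and $\zeta$ have span at most $2^j/100$;
\item the origin is positive and regular to depth $\spn(Z)$.
\end{itemize}
Let $\Phi$ denote crimping with $u=\lfloor2^j/100\rfloor$. It has bounded multiplicity at each scale. Its images have span at most $2^{k_++1}$, and their first and last pieces, which may coincide, have span larger than $2^{k_--1}$. We can append short bridges at both ends injectively. So the set $\mathcal X$ of all images satisfies
\begin{equation}\label{eq:images}
\Z(\mathcal X)\leq C\beta_{k_+}/\beta_{k_-}^2 .
\end{equation}
This bound does not grow with the number of scales. A large family of attachments must therefore contain many \emph{partners}, that is, attachments with the same image.

We read an image from the free end of $Z$, and write $d$ for the vertical distance to that end. This distance differs by at most $2^j/25$ from the corresponding distance in the attachment, and the two are equal when $d\leq2^{j-1}$. Moreover,
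\begin{equation}\label{eq:inside}
\text{all times with $d\leq0.9\,\spn(\zeta)$ belong to $\zeta$, and $d\leq2^{j+2}$ on $\zeta$.}
\end{equation}
Recall that partners have the same horizontal trajectory.

\subsection{Uniqueness of the orientations}

\begin{lemma}\label{lem:unique}
The probability that $\cA_{k'}\cap\cH_{k'}\cap\cG$ holds, and still holds after flipping some nonempty set of movable records, is $o(s/\beta)$.
\end{lemma}

\begin{proof}
Suppose that it is at least $\varepsilon s/\beta$ along a subsequence. Take $L$ large, $k_-=k_0$, and $k_+$ with $\beta_{k_+}\asymp L\beta$. By Lemma~\ref{lem:two}(b), we lose $O(s/(L\beta))$ by requiring two more conditions: there are at most $L$ records below scale $k'$, and the pieces following the $k'$-prefixes have span at most $2^{k_+}$. We fix such an $L$, and $O(\cdot)$ may now depend on it.

Let $\zeta$ be the largest flipped record, and let $\omega$ be the first piece of larger scale in the other arm. Stopping the arms there gives two attachments $a^1,a^2$, with the same $\omega$ and with mirror-image pieces $\zeta^1,\zeta^2$. We call $a=(a^1,a^2)$ a \emph{twin}, and give it the common mass of its members. For one of the two choices of the arm $Z$, the twins have mass at least $c\varepsilon s/\beta$. The maps $\Phi^i(a)=\Phi(a^i)$ have multiplicity $O(1)$ at each scale, and $\Z(\mathcal X)=O(1/\beta)$.

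\smallskip\emph{Step 1: $\omega$ stays on one side of a line.} Fold both members of a twin of scale $j$ at the origin, and translate them so that the two copies of $\omega$ coincide. Stop all paths when they first reach depth $2^j$. By positivity, $\omega$ lies on the same side of both arms $Z$, say on the right. The pieces $\zeta^1,\zeta^2$ cross the same horizontal strip, with one point on each boundary line, and they are mirror images in a vertical line. No point of this line is to the right of both. Each component of $\omega$ in the strip reaches the boundary of the strip, where it is to the right of the line. Hence it stays to the right of the line.

Label the twin so that $\zeta^1$ starts weakly to the left of the line. Then all points of $\omega$ deeper than $2^j/50$ and visited before depth $2^j$ is reached are strictly to the right of the starting point of $\zeta^1$.

The line and the upper boundary of the strip depend only on the \emph{stem} of the twin, obtained by deleting $\zeta^1$ and $\zeta^2$. We may thus follow $\omega$ until it reaches depth $2^{j^*}$, where $j^*$ is the largest scale of a twin with the same stem. The stems have mass $O(s)$. Indeed, they occur only on $\cA_{k_0}$, and on this event the conditional mean number of stems with which the two-sided bridge begins is $O(\beta)$. Since $j$ is not crowded, the twins with $j^*<j+R\log s$ have mass $O(s\cdot R\log s\cdot s^{-1/2}/\beta)=o(s/\beta)$. Discard them and call the remaining family $\cF$. Every $a\in\cF$ of scale $j$ has the following property.
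\begin{itemize}
\item[($*$)] In $\Phi^1(a)$, the point at which $\zeta^1$ starts is strictly to the left of all points with $d>2^{j+3}$ that are visited before $d$ reaches $2^{j+R\log s-1}$.
\end{itemize}

\emph{Step 2: finding partners.} Fix a subfamily of $\cF$, one of the maps $\Phi^i$, and $r,K\geq2$. For a given image, consider the scales $j$ of its preimages for which it has no preimage of scale in $[j-Kr,j-r]$. Any interval of length $Kr$ contains at most $r+1$ of them. So the twins without a partner in that range have mass $O((s/K+r)/\beta)$. The same holds for the range $[j+r,j+Kr]$.

Taking $K$ a large constant, we find a twin $a$ of scale $j$ and twins $a_1,\dots,a_4\in\cF$ of scales $j_1,\dots,j_4$ such that
\begin{align*}
\Phi^1(a_1)&=\Phi^1(a),& j-j_1&\in[R,KR],\\
\Phi^1(a_2)&=\Phi^1(a),& j-j_2&\in[4KR,4K^2R],\\
\Phi^2(a_3)&=\Phi^2(a),& j-j_3&\in[4KR,4K^2R],\\
\Phi^1(a_4)&=\Phi^1(a_3),& j_4-j_3&\in[R,KR].
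\end{align*}
Here we first restrict to the subfamily of twins that have a partner as in the last line.

\smallskip\emph{Step 3: contradiction.} By ($*$) for $a_2$, the leftmost points of $\zeta^1(a)$ have $d\leq2^{j_2+3}$.

Property ($*$) for $a_4$ only compares points that lie on the piece $\omega$ of $a_3$, and this piece is common to both members of $a_3$. The property therefore carries over to $\Phi^2(a_3)=\Phi^2(a)$, up to a factor two in the distances. So the leftmost points of $\zeta^2(a)$ have $d\leq2^{j_4+4}$. They correspond to the rightmost points of $\zeta^1(a)$.

By~\eqref{eq:inside}, both extremes are attained at times belonging to $\zeta^1(a_1)$. Therefore
\[
2^j/s\leq\wid(\zeta^1(a))\leq\wid(\zeta^1(a_1))\leq s2^{j-R},
\]
which is false for large $s$.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:renewal}}

\paragraph{A tilted measure.}
Let $\cA_k^\sharp$ be the event that $\cA_k$ holds after flipping some set of movable records. These events decrease with $k$, and $\cA_{k_0}^\sharp=\cA_{k_0}$. Define the finite measure
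\[
\mathrm d\QQ=2^{-\#\{\text{records of scale}<k'\}}\,\mathbf 1_{\{\text{no record at a crowded scale}\}}\,\mathrm d\PP .
\]
After normalization, records still occur independently, with probabilities in $[p_j/2,p_j]$ at non-crowded scales. The orientations of the records are uniform and independent. So~\eqref{eq:lower} and Lemma~\ref{lem:unique} give
\begin{equation}\label{eq:Qlower}
\QQ(\cA^\sharp_{k'})\geq cs/\beta .
\end{equation}

At non-crowded scales we have $1-p_i/2\leq(1-p_i)^{1/2}e^{p_i^2}$ and $\sum p_i^2=o(1)$. The scales in $[j,k')$ of one arm thus contribute a mean weight at most $C(q_{k'}/q_j)^{1/2}\leq C(\beta_j/\beta)^{1/2}$. Apply Lemma~\ref{lem:two}(b), grouping the possible scales $i$ of $\omega_{k_0}$ according to the dyadic size of $\beta_i$. For $k_0\leq j\leq k'$, we get
\begin{equation}\label{eq:Qupper}
\QQ\bigl(\cA_{k_0},\ \spn(\omega_{k_0})>2^j\bigr)\leq C\frac{s_{k_0}}\beta\Bigl(\frac{\beta_{k_0}}{\beta_j}\Bigr)^{1/2}+O(1/\beta).
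\end{equation}

Comparing~\eqref{eq:Qlower} with the case $j=k_0$ of~\eqref{eq:Qupper} shows that $s_{k(m^*)}\geq cs$. This holds for every fixed $m^*$, with the same $c$. Consequently $\beta_{k(m)}\asymp2^{-m}\beta$ for $m\leq m^*$. Each interval $[k(m+1),k(m))$ with $m<m^*$ contains $\asymp s$ scales. On it, $s_k\asymp s$, $\sum p_k\leq C$ and $\sum\theta_k\leq C$. By Proposition~\ref{pro:classes}, the sum of $p_k$ over its non-crowded scales is at least $c$.

\paragraph{An interval with almost no loss.}
There is an $m\in[m^*/4,m^*/2]$ such that
\begin{equation}\label{eq:noloss}
\QQ\bigl(\cA^\sharp_{k(m+1)}\setminus\cA^\sharp_{k(m)}\bigr)\leq Cs/(m^*\beta).
\end{equation}
In the corresponding interval, choose a subinterval $[k_1,k_2)$ with at least $c\Delta s$ scales and $\sum p_j\leq\Delta$. Put $k_-=k_1$ and $k_+=k(m-m_0)$. The constants $\Delta$ and $m_0$ are fixed below.

Let $\xi$ consist of the two $k_1$-prefixes and the piece $\omega=\omega_{k_1}$. Let $\zeta$ be the piece following the longer prefix. Let $\Xi$ be the set of $\xi$ with the following properties:
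\begin{itemize}
\item $\cA^\sharp_{k_1}\cap\cH_{k_1}$ holds, and $2^{k_2}<\spn(\omega)\leq2^{k_+}$;
\item the prefixes contain at most $\log s$ movable records, each of width at most $s2^{k_1}$.
\end{itemize}
Write $\pi(\xi)=\beta\,\QQ(\xi)$. The failure of $\cH_{k_1}$ is negligible, since $\QQ(\cA_{k_1}^\sharp\setminus\cH_{k_1})\leq\PP(\cA_{k_1}\setminus\cH_{k_1})$. The condition on $\omega$ holds if each arm has no record in $[k_1,k_2)$ and some record in $[k_2,k_+)$. By~\eqref{eq:Qlower}, \eqref{eq:Qupper} and the independence of the records,
\[
\pi(\Xi)\geq\bigl(c-C\Delta-Ce^{-cm_0}-C2^{-m^*/4}-o(1)\bigr)s .
\]
We fix $\Delta$ small and $m_0$ large, independently of $m^*$, so that $\pi(\Xi)\geq cs$ for large $m^*$. Losing a factor two, we assume that $\zeta$ always belongs to the same arm. If this is the past arm, we exchange the two ends in the definition of broad pieces.

Let $[\xi]$ be the class of $\xi$ under flips of movable records. If $\xi$ contains $r$ records, then $\QQ(\xi)\leq C2^{-r}\mu^{-|\xi|}q_{k_1}q_{k'}/q_{k_+}$. Hence
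\begin{equation}\label{eq:class}
\pi([\xi])\leq C\mu^{-|\xi|}.
\end{equation}

Call $j\in[k_1+2R,k_2-2R]$ \emph{admissible} if it is $A$-smooth and no broad or narrow piece of index $j$ has a crowded scale. For a large constant $A$, there are at least $cs$ admissible indices. From now on, $\zeta$ is a broad or narrow piece of admissible index. Call $(\xi,\zeta)$ \emph{compatible} if some flips of movable records turn it into an attachment. Incompatible pairs violate $\cA^\sharp_{k_2}$. Given $\xi$, the $\QQ$-probability of $\zeta$ is at least $c\beta_{k_1}\PP(\zeta)$. So~\eqref{eq:noloss} yields
\begin{equation}\label{eq:incompatible}
\sum_{\substack{\xi\in\Xi,\ \zeta\\\text{incompatible}}}\pi(\xi)\PP(\zeta)\leq\frac{Cs}{m^*\beta_{k_1}} .
\end{equation}

\paragraph{Narrow pieces exclude broad ones.}
For each class $[\xi]\subset\Xi$ and each compatible narrow $\zeta$, choose one attachment and give it the weight $\pi([\xi])\PP(\zeta)$. By Proposition~\ref{pro:classes} and~\eqref{eq:incompatible}, the total weight is at least $cs/\beta_{k_1}$ when $m^*$ is large. By~\eqref{eq:class}, each image $\gamma$ receives weight at most $C\mu^{-|\gamma|}$ from each index. By~\eqref{eq:images}, $\Z(\mathcal X)\leq C/\beta_{k_1}$.

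Consider the attachments that have partners at fewer than $\delta s$ indices exceeding their own index by $R$ or more. For a given image, they occupy at most $\delta s+R+1$ indices. Their total weight is thus at most $C(\delta s+R)/\beta_{k_1}$, and we discard them for a small constant $\delta$. Since $\sum_\zeta\PP(\zeta)\leq C/\beta_{k_1}$, the remaining attachments come from a union of classes $\Xi'$ with $\pi(\Xi')\geq cs$.

Take a remaining attachment, built on $\xi$, and one of these partners, of index $j$. Put $T=2^j$. By~\eqref{eq:inside}, the times of $\xi$ at depth at most $2C_4T$ belong to the narrow piece of the partner. Their horizontal range is therefore at most $T/4$. Flipping $\omega$ at most doubles this bound, and flipping the other movable records adds $o(T)$. For every member of $[\xi]$, the arm $Y$ thus reaches depth $2C_4T$ while staying at horizontal distance less than $T$ from the end of the other prefix. After folding, any broad piece of index $j$ attached there crosses $Y$.

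So each $\xi\in\Xi'$ is incompatible with all broad pieces of $\delta s$ admissible indices. By Proposition~\ref{pro:classes}, the sum in~\eqref{eq:incompatible} is at least $cs\cdot\delta s\cdot c/(s\beta_{k_1})$. For large $m^*$, this is a contradiction.\qed

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}

We still assume~\eqref{eq:H}. By Proposition~\ref{pro:renewal}, there is an $A$ such that $s_l\leq A$ for infinitely many $l$. Take such an $l$, large, and let $t=2^l$. Constants may now depend on $A$, but not on $l$.

Since $s_{l+i}\leq A+i$, Proposition~\ref{pro:classes} and~\eqref{eq:theta} show that
\begin{equation}\label{eq:growth}
\beta(Kt)/\beta(t)\to\infty\quad\text{as }K\to\infty,\text{ uniformly in such }l.
\end{equation}
We also have $\beta_{l-i}\leq A\beta_l/(i+1)$. By Lemma~\ref{lem:pieces}, the pieces whose span and width lie in $[ct,Ct]$ therefore have mass at least $c/\beta_l$. By opening and flipping, we may also require that $X_1\geq ct$. Given an integer $m$, we can thus find a vector $v\in[ct,Ct]^2$ such that the set $\mathcal J$ of these pieces with $|X-v|\leq t/m$ has mass at least $c/(m^2\beta_l)$. Let $\bar v=(-v_1,v_2)$.

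\paragraph{Lenses.}
Let $\ell=\lceil\beta_l\rceil$. A \emph{pattern} is a sequence of $4\ell$ pieces with the following properties.
\begin{itemize}
\item Each of the index intervals $[\ell,1.1\ell]$ and $[2.5\ell,2.6\ell]$ contains $m$ pieces of $\mathcal J$ and, later, $m$ flipped pieces of $\mathcal J$.
\item All other pieces have diameter at most $c't$, where $c'$ is small enough to exclude $\mathcal J$. The partial sums of their displacements have norm at most $C't$.
\end{itemize}
By Lemma~\ref{lem:pieces}, $4\ell$ given pieces all have diameter at most $c't$ with probability at least $c$. For such pieces, $\EE X_1^2\leq Ct^2/\beta_l$ and $\EE\spn\leq Ct/\beta_l$. Kolmogorov's and Markov's inequalities then control the partial sums, with $C'$ independent of $m$. Summing over the positions of the $4m$ large pieces shows that a pattern has probability at least $c_m>0$.

A \emph{lens} is a sequence of $\ell$ pieces with two \emph{states}, obtained by concatenating the pieces in the given order or in the reverse order. The two states have the same endpoints. We require that, up to parametrization, one state follows the polygon $0,mv,mv+m\bar v$ within distance $C''t$, and the other follows $0,m\bar v,mv+m\bar v$. Here $C''$ is a large constant independent of $m$. However a sequence of pieces is divided into consecutive groups of $\ell$, each pattern contains a group that is a lens. We fix $m$ so large that the rhombus bounded by the two polygons has an inscribed circle of radius at least $(10C''+10)t$.

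Let $\Lambda(b)$ be the maximal number of disjoint patterns in a bridge $b$, and let $T=Kt$, where $K\geq128$ is a power of two. For a concatenation of $N$ independent pieces, $\EE2^{-\Lambda}\leq Ce^{-cN/\ell}$. By~\eqref{eq:ren}, its span is at least $T/2$ with probability at most $CN/\beta(T)$. The Cauchy--Schwarz inequality and summation over $N$ give
\begin{equation}\label{eq:penalized}
\sum_{b:\ \spn(b)\geq T/2}\mu^{-|b|}2^{-\Lambda(b)/2}\leq C\beta(t)\bigl(\beta(t)/\beta(T)\bigr)^{1/2}.
\end{equation}

\paragraph{Many lenses can be switched.}
Unfold a typical walk into a chain, with $M=Cn/T^2$. By~\eqref{eq:tame}, it has at least $cM$ slopes. Divide the pieces of each slope into groups of $\ell$, and consider the groups that are lenses lying at vertical distance more than $t$ from both ends of the slope. Let $G$ be their number. Switching their states gives $2^G$ chains with the same length, the same $D_i$ and the same lenses. Call a lens \emph{free} if the original walk remains self-avoiding when this lens alone is switched.

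The coding lemma of~\cite{PPZ} implies the following. For a conjunction of constraints on $G$ binary variables, each involving at most two variables, at most $2^{G-i/2}$ solutions have $i$ or more variables that cannot be changed individually. For fixed end parts, self-avoidance of the refolded walk is such a conjunction. The typical walks with at most $M$ free lenses therefore have mass at most
\[
e^{o(n)}2^{M/2}\sum_{\text{chains }\gamma}\mu^{-|\gamma|}2^{-G(\gamma)/2},
\]
where the sum is over chains with at least $cM$ slopes.

Cut at every junction. Only boundedly many disjoint patterns of a block come within vertical distance $4t$ of its ends, and the others are patterns of the original slope. So $G\geq\sum_b(\Lambda(b)-C)$, the sum being over the blocks. Apply Proposition~\ref{pro:chain} for each value of $G$ and of the number of slopes, and use~\eqref{eq:penalized} and $s_l\leq A$. The mass is at most
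\[
e^{o(n)}C^M\bigl(\beta(t)/\beta(T)\bigr)^{cM},
\]
with $c,C$ independent of $K$. By~\eqref{eq:growth}, we can fix $K$, independently of $l$, so that this tends to zero. Hence a typical walk has at least $cn/t^2$ free lenses.

\paragraph{Free lenses enclose holes.}
The two states of a free lens form a closed curve. It has nonzero winding number around every point within distance $2t$ of the center of the rhombus. The parts of the walk before and after the lens avoid this curve, except at their endpoints. They leave these endpoints outside the open horizontal strip spanned by the lens, so they stay in the region of winding number zero. Every point of the disc of radius $t$ around the center is thus at distance between $t$ and $Ct$ from the walk.

From such a point, follow the horizontal half-line toward the present state of the lens. It does not meet the other state, so it first meets the walk in this lens. A point therefore belongs to at most two of these discs. We conclude that, for a typical walk $\gamma$,
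\[
\operatorname{Area}\{x\in\mathbb R^2:\ t\leq\operatorname{dist}(x,\gamma)\leq Ct\}\geq cn ,
\]
with $c$ and $C$ independent of $l$.

\paragraph{Conclusion.}
Apply this to $N$ scales $l$ with $s_l\leq A$, so far apart that the corresponding sets are disjoint. For some $L$, the $L$-neighborhood of a typical walk has area at least $cNn$. By Lemma~\ref{lem:count}, this area is at most $Cn$, with $C$ independent of $L$. Taking $N$ large refutes~\eqref{eq:H}.

Finally, convexity and the lattice symmetries give $f(\|h\|_\infty e_1)\leq f(h)\leq f(\|h\|_1e_1)$. This yields the statement along each direction.\qed

\subsection{Proof of Corollary~\ref{cor:main}}

The first claim follows from $f(h)-f(0)\leq\langle\nabla f(h),h\rangle$.

For the second, $\nu_\lambda$ is the support function of $\{f\leq\lambda\}$, and $f(h)>\lc$ for $h\neq0$~\cite[Section~2.3]{KV}. With $\lambda=f(re_1)$ and $r>0$, we get $\nu_\lambda(x)\leq r\|x\|_1$, and Theorem~\ref{thm:main} applies.

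For the third, suppose that $J(v)-J(0)\geq c|v|^2$ near $0$. Since $J$ is convex with bounded domain, such a bound then holds everywhere, and~\eqref{eq:H} follows by duality.

For the last, $\langle h,X\rangle\leq c|X|^2/n+n|h|^2/(4c)$, so bounded expectations would again imply~\eqref{eq:H}.\qed

\begin{thebibliography}{99}
\bibitem{APPP} E.~Arik\"ok, C.~Panagiotis, N.~Pischke and T.~Powell. Quantitative sub-ballisticity of self-avoiding walk on $\mathbb Z^d$. arXiv:2610.40520, 2026.
\bibitem{Beaton} N.~R.~Beaton. The critical pulling force for self-avoiding walks. \emph{J. Phys. A} 48, 2015.
\bibitem{DCH} H.~Duminil-Copin and A.~Hammond. Self-avoiding walk is sub-ballistic. \emph{Comm. Math. Phys.} 324:401--423, 2013.
\bibitem{Erickson} K.~B.~Erickson. The strong law of large numbers when the mean is undefined. \emph{Trans. Amer. Math. Soc.} 185:371--381, 1973.
\bibitem{Frankl} P.~Frankl. The shifting technique in extremal set theory. In \emph{Surveys in Combinatorics 1987}. Cambridge University Press, 1987.
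\bibitem{Grimmett} G.~R.~Grimmett. SAWs, trails, kites, patterns. arXiv:2611.00816, 2026.
\bibitem{HW} J.~M.~Hammersley and D.~J.~A.~Welsh. Further results on the rate of convergence to the connective constant of the hypercubical lattice. \emph{Quart. J. Math. Oxford} 13:108--110, 1962.
\bibitem{HS} T.~Hara and G.~Slade. Self-avoiding walk in five or more dimensions. I. The critical behaviour. \emph{Comm. Math. Phys.} 147:101--136, 1992.
\bibitem{IV08} D.~Ioffe and Y.~Velenik. Ballistic phase of self-interacting random walks. In \emph{Analysis and Stochastics of Growth Processes and Interface Models}. Oxford University Press, 2008.
\bibitem{IV10} D.~Ioffe and Y.~Velenik. The statistical mechanics of stretched polymers. \emph{Braz. J. Probab. Stat.} 24:279--299, 2010.
\bibitem{Kesten} H.~Kesten. On the number of self-avoiding walks. \emph{J. Math. Phys.} 4:960--969, 1963.
\bibitem{KV} K.~Khettabi and Y.~Velenik. Typical geometry of self-repelling polymers in a constant force field. arXiv:2606.24352, 2026.
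\bibitem{Lu} Z.~Lu. Counting and displacement of square-lattice self-avoiding walks. arXiv:2612.12470, 2026. Also posted under the title \emph{A power improvement of the Hammersley--Welsh bound for square-lattice self-avoiding walks}.
\bibitem{MS} N.~Madras and G.~Slade. \emph{The Self-Avoiding Walk}. Birkh\"auser, 1993.
\bibitem{NP} J.~Neveu and J.~Pitman. Renewal property of the extrema and tree property of the excursion of a one-dimensional Brownian motion. In \emph{S\'eminaire de Probabilit\'es XXIII}. Springer, 1989.
\bibitem{Nienhuis} B.~Nienhuis. Exact critical point and critical exponents of $O(n)$ models in two dimensions. \emph{Phys. Rev. Lett.} 49:1062--1065, 1982.
\bibitem{OAI} OpenAI. Renewal and changes of law for critical honeycomb walks. Preprint, github.com/openai/math, 2026.
\bibitem{PPZ} R.~Paturi, P.~Pudl\'ak and F.~Zane. Satisfiability coding lemma. \emph{Chicago J. Theoret. Comput. Sci.}, Article 11, 1999.
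\bibitem{Pincus} P.~Pincus. Excluded volume effects and stretched polymer chains. \emph{Macromolecules} 9:386--388, 1976.
\end{thebibliography}

\end{document}
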